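\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arccosh}{arccosh}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The exact arithmetic criterion for the Parreau--Widom condition
on the almost Mathieu spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
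We determine, for every coupling $\lambda\ne0$ and every irrational frequency,
whether the spectrum of the almost Mathieu operator is a Parreau--Widom set.
It is one if and only if $\sum_n a_{n+1}e^{-q_n|\ln|\lambda||}<\infty$, where
$a_n$ and $q_n$ are the partial quotients and the denominators of the continued
fraction of the frequency. Moreover, the same series decides whether the Lyapunov
exponent is absolutely continuous and whether the density of states belongs to
$L\log L$. When the series diverges, the Lyapunov exponent has infinite variation
near every point of the spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The almost Mathieu operator (AMO) acts on $\ell^2(\Z)$ by
\[
(H_x\psi)_m=\psi_{m+1}+\psi_{m-1}+2\lambda\cos2\pi(x+m\alpha)\,\psi_m .
\]
The coupling $\lambda$ is real and nonzero, the frequency $\alpha$ is irrational,
and the phase $x$ lies in $\T=\R/\Z$. The spectrum $\Sigma$ and the density of
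states measure $N$ do not depend on $x$. If $H_x\psi=E\psi$, the vectors
$v(m)=(\psi_m,\psi_{m-1})^T$ satisfy $v(m)=A_m(x,E)v(0)$ for $m\geq0$, where
\[
A(x,E)=\begin{pmatrix}E-2\lambda\cos2\pi x&-1\\1&0\end{pmatrix},\qquad
A_m(x,E)=A(x+(m-1)\alpha,E)\cdots A(x,E).
\]
The Lyapunov exponent (LE) of this cocycle is tied to $N$ by the Thouless formula:
\[
L(E)=\lim_{m\to\infty}\frac1m\int_\T\ln\|A_m(x,E)\|\,dx=\int\ln|E-E'|\,dN(E').
\]
Bourgain and Jitomirskaya \cite{BJ} proved that $L=\max\{0,\ln|\lambda|\}$ on
$\Sigma$. Hence
\[
g(E)=L(E)-\max\{0,\ln|\lambda|\}
\]
is the Green function of $\C\setminus\Sigma$ with pole at infinity. It is
continuous on $\C$, vanishes exactly on $\Sigma$, and is concave on each gap.

The Parreau--Widom condition asks that the critical values of $g$ be summable. It
is the basic hypothesis in the function theory of infinitely connected domains
\cite{Widom} and in the inverse theory of reflectionless operators \cite{SY,VY}.
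Positive results for quasiperiodic operators have come from the stronger property
of homogeneity in the sense of Carleson, see Jones and Marshall \cite{JMa}.
Damanik, Goldstein, Schlag and Voda \cite{DGSV} proved homogeneity for positive LE
and strongly Diophantine frequencies. Let $p_n/q_n$ be the convergents of
$\alpha$, so that $q_{n+1}=a_{n+1}q_n+q_{n-1}$, and put
\[
\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}.
\]
Leguil, You, Zhao and Zhou \cite{LYZZ} obtained homogeneity for the noncritical AMO
with $\beta(\alpha)=0$. Liu and Shi \cite{LiuShi} treated $0<\beta(\alpha)<\infty$
at sufficiently small coupling.

In the other direction, Avila, Last, Shamis and Zhou \cite{ALSZ} discovered that
the Parreau--Widom condition can fail at any coupling. They showed that it fails
when $|\ln|\lambda||<\beta(\alpha)/3$. To our knowledge, the location of the
transition has remained open. We find it, and we also decide every case on the
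transition line.

\subsection{Main results}

\begin{definition}
A \emph{gap} is a bounded component $G$ of $\R\setminus\Sigma$. Its \emph{height}
is $h(G)=\max_G g$. The set $\Sigma$ is \emph{Parreau--Widom} if
$\sum_Gh(G)<\infty$.
\end{definition}

\begin{theorem}\label{main}
Let $\alpha$ be irrational and $\lambda\neq0$. The following are equivalent.
\begin{enumerate}
\item The frequency and the coupling satisfy
\begin{equation}\label{series}
\sum_{n}a_{n+1}\,e^{-q_n|\ln|\lambda||}<\infty .
\end{equation}
\item $\Sigma$ is Parreau--Widom.
\item $L$ is absolutely continuous on every compact interval of $\R$.
\item $N$ has a density $N'$, and $\int N'\ln^+N'\,dE<\infty$.
\end{enumerate}
If \eqref{series} fails, then $L$ has infinite variation on every open interval
that meets $\Sigma$.
\end{theorem}

\begin{corollary}\label{cor}
$\Sigma$ is Parreau--Widom if $|\ln|\lambda||>\beta(\alpha)$, and it is not if
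$|\ln|\lambda||<\beta(\alpha)$. For each $|\lambda|\ne0,1$, both alternatives
occur among the frequencies with $\beta(\alpha)=|\ln|\lambda||$.
\end{corollary}

For the last assertion, take $a_{n+1}=\lceil n^{-s}e^{q_n|\ln|\lambda||}\rceil$
with $s=2$ and with $s=1$.

\medskip
\noindent\textbf{Remark (a):} For $|\lambda|\neq1$ the measure $N$ is absolutely
continuous at every irrational frequency, by Avila and Damanik \cite{AD}. Thus in
the range $0<|\ln|\lambda||<\beta(\alpha)$ the integrated density of states is
absolutely continuous, while its conjugate function $L$ is not of bounded
variation.

\smallskip
\noindent\textbf{Remark (b):} Under \eqref{series}, the theorem of Christiansen,
Simon and Zinchenko \cite{CSZ} shows that the Chebyshev polynomial of $\Sigma$ of
degree $m$ has norm $O(\max\{1,|\lambda|\}^m)$ on $\Sigma$.

\subsection{Remarks on related results and methods}

The line $\ln|\lambda|=\beta(\alpha)$ also separates singular continuous spectrum
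from almost sure Anderson localization, see Avila, You and Zhou \cite{AYZ}.
Corollary \ref{cor} shows that the same line is visible in the geometry of
$\Sigma$ alone. Our proof uses neither localization nor reducibility.

Several of our tools are borrowed. We work with complex phases through Avila's
global theory \cite{Avila}. The choice of a good horizontal line in Section
\ref{sec:labels} goes back to Sorets and Spencer \cite{SS}, and Lemma \ref{cone}
is a form of the Avalanche Principle of Goldstein and Schlag \cite{GS}. Relation
\eqref{gordon} combines Gordon's argument \cite{Gordon} with Chambers' formula
\cite{Chambers}. We bound the measure of a piece of $\Sigma$ by estimating $L$
slightly off the real axis and applying an observation of Surace \cite{Surace}.
This follows Last and Shamis \cite{LS} and \cite{ALSZ}.

\subsection{Outline of the argument}

Let $\lambda>1$, $q=q_n$ and $\delta=q\alpha-p_n$. Sampled at multiples of $q$, a
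solution nearly satisfies a scalar three-term recurrence. The coefficient is the
trace of the periodic approximant, evaluated at a phase that advances by $\delta$
at each step. Near each of the $2q$ band edges this coefficient forms a quadratic
well of width $w\asymp\lambda^{-q/2}/q$. One expects the well to open about
$w/|\delta|$ gaps of height about $w$. Their total height is then about
$qw^2/|\delta|\asymp a_{n+1}\lambda^{-q}$, which is the $n$th term of
\eqref{series}.

The obstacle is the error in the recurrence. It has size
$|\delta|\lambda^qe^{o(q)}$, and so it hides the well exactly in the cases where
the series might converge. We therefore cut the orbit in the middle of a strongly
hyperbolic block, and use a frame adapted to that block (Lemma \ref{frame}). In
this frame the main part of the error only changes the trace, and the change is
real analytic. What remains is smaller by a factor $e^{-cq}$. This is accurate
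enough for upper and lower bounds that match up to constants.

Section \ref{sec:prelim} recalls known facts, and Section \ref{sec:labels} bounds
the label of a gap in terms of its height. In Section \ref{sec:main} we state the
key estimate, Lemma \ref{key}, and deduce Theorem \ref{main} from it. Sections
\ref{sec:prep}--\ref{sec:lower} prove Lemma \ref{key}. Three elementary lemmas are
collected in the Appendix.

\subsection{Notation}

\begin{notation}
The positive constants $c,C$ depend at most on $\lambda$ and $\alpha$, and may
change from line to line. Constants with a subscript are fixed. The Lebesgue
measure of $S\subset\R$ is $|S|$. We omit $E$ from the arguments of a function
when it is fixed.
\end{notation}

\begin{notation}
When $n$ is fixed we write $p=p_n$, $q=q_n$ and $\delta=q\alpha-p$. Recall that
\[
\tfrac1{2q_{n+1}}<|\delta|<\tfrac1{q_{n+1}},\qquad
a_{n+1}\le\tfrac{q_{n+1}}{q}\le2a_{n+1},\qquad
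\dist(m\alpha,\Z)>\tfrac1{2q}\quad(0<m<q).
\]
The symbol $o(1)$ refers to $n\to\infty$, and $\tO(Y)$ is a quantity of norm at
most $e^{o(q)}Y$. Both are uniform in the energies and phases under
consideration.
\end{notation}

\section{Preliminaries}\label{sec:prelim}

The shift $x\mapsto x+\frac12$ changes the sign of $\lambda$. By Aubry duality
\cite{AS}, the map $E\mapsto\lambda E$ carries $\Sigma$, $N$ and $g$ for the
coupling $1/\lambda$ to those for the coupling $\lambda$. It is thus enough to
consider $\lambda\ge1$. Unless stated otherwise we assume
\[
\lambda>1,\qquad \gamma=\ln\lambda .
\]

\subsection{Facts about the cocycle}

\emph{Complex phases.} For $E\in\C$, let $L(E,y)$ be the LE of
$x\mapsto A(x+iy,E)$. By \cite{Avila}, the LE of an analytic $SL(2,\C)$ cocycle
over an irrational rotation is convex and piecewise affine in $y$, with slopes in
$2\pi\Z$. Where it is positive, the cocycle is uniformly hyperbolic if and only if
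the LE is affine near that $y$. In our case $L(E,y)$ is even in $y$, because the
cosine is even and $A^T=\diag(1,-1)A\diag(1,-1)$. Also
$L(E,y)=\gamma+2\pi|y|+o(1)$ as $|y|\to\infty$. Hence, as in the appendix of
\cite{Avila},
\[
L(E,y)=\gamma+\max\{g(E),2\pi|y|\}.
\]
So the cocycle at height $y$ is uniformly hyperbolic exactly when
$2\pi|y|\ne g(E)$. Its invariant directions are holomorphic in the strip
$2\pi|\Im z|<g(E)$. A cocycle that is not uniformly hyperbolic has a nonzero
bounded orbit \cite{DFLY}. After a shift of this orbit, we see that every
$E\in\C$ has a resonant phase in the following sense.

\begin{definition}
A point $z$ with $\Im z=g(E)/2\pi$ is a \emph{resonant phase} for $E$ if
$H_z\psi=E\psi$ has a nonzero solution with $|v(m)|\le2|v(0)|$ for all $m\in\Z$.
\end{definition}

\emph{Upper bounds.} For every $E$, we have
$\limsup_m\frac1m\sup_x\ln\|A_m(x,E)\|\le L(E)$ by unique ergodicity
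\cite{Furman}. Write $A^{\alpha'}_m$ for the product with frequency $\alpha'$. By
compactness of $\Sigma$ and submultiplicativity, for each $\epsilon>0$ there are
$\rho_\epsilon,C_\epsilon>0$ such that
\begin{equation}\label{upper}
\|A_m^{\alpha'}(z,E)\|\le C_\epsilon e^{(\gamma+\epsilon)m}\quad(m\ge0)
\qquad\text{if }\ |\alpha'-\alpha|,\ |\Im z|,\ \dist(E,\Sigma)\le\rho_\epsilon .
\end{equation}

\emph{Gap labels.} For $E$ in a gap, $N((-\infty,E])\equiv k\alpha\pmod1$, where
$|k|$ is the absolute value of the degree of the stable direction
$\T\to\R\mathbb P^1$, see \cite{JMo,DF}. We call $k$ the label of the gap.
Distinct gaps have distinct labels.

\emph{Periodic approximants.} Chambers' formula \cite{Chambers} states that
\begin{equation}\label{chambers}
\tau(z,E):=\tr A_q^{p/q}(z,E)=\Delta(E)-2\lambda^q\cos2\pi qz,
\end{equation}
where $\Delta$ is a real monic polynomial of degree $q$. By Floquet theory,
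$\tau(z,E)=\det(E-\mathsf H(z))$. Here $\mathsf H(z)$ is the $q\times q$ matrix of
the operator with frequency $p/q$, phase $z$ and Floquet multiplier $i$. It is
Hermitian for real $z$, and its spectrum then lies within $o(1)$ of $\Sigma$
\cite{AS}. For real $x$ and $|z-x|\le1$ we have
$\|\mathsf H(z)-\mathsf H(x)\|\le C|z-x|$. Therefore
\begin{equation}\label{bauer}
\tau(z,E)=0\quad\Longrightarrow\quad
\dist(E,\operatorname{spec}\mathsf H(x))\le C|z-x| .
\end{equation}

\subsection{Two lemmas from potential theory}

Both lemmas are valid for $\lambda=1$ as well.

\begin{lemma}\label{mass}
Let $F$ be holomorphic on an open set $\Omega\subset\C$. Suppose that
$\{|F|\le2\}$ is compact in $\Omega$, and that $F$ takes each value at most $d$
times on it. Then
\[
N(\{|F|\le1\})\le Cd\max_{|F|\le2}g .
\]
\end{lemma}

\begin{proof}
Fix a smooth $\chi\ge0$ that equals $1$ on the unit disc and is supported in the
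disc of radius $2$. Since $\nabla^2g=2\pi N$,
\[
2\pi\int\chi\circ F\,dN=\iint_\Omega g\cdot\big((\nabla^2\chi)\circ F\big)\,|F'|^2 .
\]
Now change variables in the last integral.
\end{proof}

\begin{lemma}\label{riesz}
If $L$ has finite variation on an open interval $I$, then $N$ has a density $N'$
on $I$, and $N'\ln^+N'$ is locally integrable on $I$.
\end{lemma}

\begin{proof}
As a distribution, $L'$ is a multiple of the Hilbert transform $\mathcal HN$. Let
$0\le\varphi\in C_c^\infty(I)$. Then $\mathcal H(\varphi N)-\varphi\mathcal HN$ is
a smooth function. Subtract from $\varphi N$ a smooth compactly supported function
with the same integral and disjoint support, and call the result $\mu$. Then
$\mathcal H\mu$ is a locally finite measure, and it is $O(E^{-2})$ at infinity. By
the theorem of F. and M. Riesz, $\mu$ has a density in the real Hardy space
$H^1(\R)$. A function in $H^1(\R)$ is locally in $L\log L$ on any open set where
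it is nonnegative \cite[Chapter III]{Stein}.
\end{proof}

\section{The height and the label of a spectral gap}\label{sec:labels}

\begin{lemma}\label{label}
There are $c_0\in(0,\gamma/100)$ and $C_0$ with the following property. Put
$t_n=e^{-c_0q_n}$. If $n$ is large and $h(G)\ge t_n$, then the label of $G$
satisfies $|k|\le C_0q_n$.
\end{lemma}

\begin{proof}
Put $\epsilon=\gamma/100$, $c_0=\epsilon/20$ and $m=C_1q$, where $C_1$ is a large
integer. Choose $E\in G$ with $g(E)=t_n$. Then $\dist(E,\Sigma)=o(1)$.

The upper left entry $f_l$ of $A_l$ is a trigonometric polynomial of degree $l$.
Its two extreme coefficients have modulus $\lambda^l$. In terms of its zeros,
\[
\ln|f_l(z)|=l\gamma+\sum_{j=1}^{2l}\ln|2\sin\pi(z-z_j)| .
\]
For $y\ne0$, the function $x\mapsto\ln|2\sin\pi(x+iy)|$ has nonnegative mean and
variation $2\ln\coth\pi|y|$. Moreover $\ln\|A_l(z)\|$ changes by at most $C$ when
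$z$ is replaced by $z+\alpha$. Averaging over $q$ shifts and using the
Denjoy--Koksma inequality, we get for all real $x$
\[
\ln\|A_l(x+iy)\|\ge l\gamma-Cq-\frac2q\sum_{j=1}^{2l}\ln\coth\pi|y-\Im z_j| .
\]
Each term of the sum has mean at most $c_0q+C$ over $y\in(0,t_n/2\pi)$. For $l=m$
and $l=2m$ there are $6m$ terms in all. So, if $C_1$ is large, there is
$y\in(0,t_n/2\pi)$ such that on the whole line $\Im z=y$
\[
e^{(\gamma-\epsilon)m}\le\|A_m(z)\|\le e^{(\gamma+\epsilon)m},\qquad
\|A_{2m}(z)\|\ge e^{(2\gamma-\epsilon)m}.
\]
The upper bound here comes from \eqref{upper}.

Let $P(z)$ be the projection onto the stable direction along the unstable one. It
is holomorphic for $|\Im z|<t_n/2\pi$. Apply Lemma \ref{cone} to
$B_j=A_m(z+jm\alpha)$, with $\sigma=e^{(\gamma-\epsilon)m}$ and
$\theta=e^{-4\epsilon m}$. It gives $\|A_m(z)P(z)\|\le1/100$ on the line
$\Im z=y$. By complex conjugation the same holds on $\Im z=-y$, and by the maximum
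principle it holds on $\R$.

For real $x$, it follows that $\|A_m(x)\|\ge100$ and that the stable direction is
within $10^{-3}$ of the direction most contracted by $A_m(x)$. These two
directions thus have the same degree. Put $Q=A_m^TA_m$. The degree of the most
contracted direction is the winding number of $Q_{11}-Q_{22}+2iQ_{12}$. This
trigonometric polynomial has degree at most $2m$ and no real zeros. Hence
$|k|\le2m$.
\end{proof}

Let $M(t)$ be the number of gaps with $h(G)\ge t$. For large $n$, Lemma
\ref{label} gives
\begin{equation}\label{Mt}
M(t_n)\le Cq_n .
\end{equation}
Any $q_n$ consecutive multiples of $\alpha$ are $1/(2q_n)$-separated in $\T$. So
for every interval $I$ we also have
\begin{equation}\label{count}
\#\{G:\ h(G)\ge t_n,\ G\cap I\neq\emptyset\}\le C\big(1+q_nN(I)\big).
\end{equation}

\section{Theorem \ref{main} from a sharp estimate at a single scale
(Lemma \ref{key})}\label{sec:main}

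\subsection{The sharp estimate at a single scale}

We fix
\[
c_1=c_0/12,\qquad \kappa=c_1/100 .
\]
We call $n$ \emph{critical} if $q_{n+1}\ge\lambda^{q_n}e^{-\kappa q_n}$. The
other indices contribute a convergent series to \eqref{series}.

\begin{lemma}\label{key}
There are $c,C>0$ such that the following hold.
\begin{enumerate}
\item For all large $n$,
\[
\int_{t_{n+1}}^{t_n}M(t)\,dt\le Ca_{n+1}\lambda^{-q_n}+e^{-cq_n}.
\]
\item To each large critical $n$ one can assign a compact set $S_n\subset\R$ with
\[
|\Sigma\cap S_n|\le\exp\big(-c\,a_{n+1}\lambda^{-q_n/2}\big).
\]
\item These sets can be chosen so that, for each interval $I$ with $N(I)>0$ and
all critical $n\ge n(I)$,
\[
N(I\cap S_n)\ge cN(I)\lambda^{-q_n/2}.
\]
\end{enumerate}
\end{lemma}

\subsection{The proof of Theorem \ref{main}}

Let first $\lambda=1$, so that \eqref{series} fails. Then $|\Sigma|=0$
\cite{Last,AK}, and (4) fails. By Lemma \ref{riesz}, $L$ has infinite variation on
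every open interval that meets $\Sigma$. So (3) fails, and (2) fails by the
implication (2)$\Rightarrow$(3) below, which holds for every $\lambda$. Now let
$\lambda>1$.

(1)$\Rightarrow$(2). We have $\sum_Gh(G)=\int_0^\infty M(t)\,dt$. The function $M$
vanishes for large $t$, and it is finite for $t>0$ by \eqref{Mt}. It remains to
sum (1) of Lemma \ref{key} over $n$.

(2)$\Rightarrow$(3). On the convex hull of $\Sigma$, we have $g=\sum_Gg\mathbf1_G$.
By concavity on $G$, each term is absolutely continuous and has variation $2h(G)$.
Hence the sum is absolutely continuous. On the two remaining half-lines, $g$ is
monotone, smooth, and continuous up to the endpoint.

(3)$\Rightarrow$(4). This is Lemma \ref{riesz} with $I\supset\Sigma$.

By Lemma \ref{riesz}, both (4)$\Rightarrow$(1) and the last assertion of the
theorem follow from one statement. Suppose that $N(I)>0$, that $N$ has a density
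on the interval $I$, and that $\int_IN'\ln^+N'\,dE<\infty$. We claim that
\eqref{series} holds.

For critical $n$ put $Y_n=\frac c2a_{n+1}\lambda^{-q_n/2}$, with $c$ as in Lemma
\ref{key}. For large $n$ we have $\lambda^{q_n/3}\le Y_n\le q_{n+1}$, so the
intervals $[Y_n/2,Y_n]$ are pairwise disjoint. By (2) of Lemma \ref{key}, the part
of $I\cap S_n$ where $N'\le e^{Y_n}$ has $N$-measure at most $e^{-Y_n}$. Then (3)
gives
\[
N(\{E\in I:\ln N'(E)>Y_n\})\ge\tfrac c2N(I)\lambda^{-q_n/2}.
\]
Consequently
\[
\int_IN'\ln^+N'\,dE=\int_0^\infty N(\{E\in I:\ln N'(E)>Y\})\,dY
\ge\frac{c^2}8N(I)\sum_{n\text{ large, critical}}a_{n+1}\lambda^{-q_n}.
\]
This proves the claim and the theorem.\qed

\section{Preparation for the proof of Lemma \ref{key}}\label{sec:prep}

If $q_{n+1}\le e^{c_0q_n/2}$, then $n$ is not critical, and (1) of Lemma \ref{key}
follows from \eqref{Mt}. In Sections \ref{sec:prep}--\ref{sec:lower} we therefore
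assume that $n$ is large and $q_{n+1}>e^{c_0q/2}$. Put
\begin{gather*}
X=\max\{1,|\delta|\lambda^q\},\qquad \Lambda=(2\pi q)^2\lambda^q,\qquad
r=e^{-\kappa q},\qquad R=Xr^{-6},\qquad R'=Xr^{-7},\\
\omega=Xe^{-c_1q},\qquad \eta=1+\omega,\qquad b=\sqrt{\eta/\Lambda}.
\end{gather*}
The number $R$ will bound the error before the change of frame, and $\omega$ the
error after it. Since $|\delta|\le X\lambda^{-q}\le e^{-6c_1q}$, we have
\begin{equation}\label{sizes}
\sqrt{R'\lambda^{-q}}\le e^{-5c_1q/2},\qquad
e^{c_1q}|\delta|\le b\le e^{-3c_1q},\qquad R/\Lambda=o(b),\qquad \eta=o(R).
\end{equation}

Let $\mathcal E$ be the set of $E\in\C$ such that $g(E)\le t_n$ or
$|\Delta(E)|\le4\lambda^q$. In the second case $\tau(\cdot,E)$ has a zero with
$|\Im z|\le C/q$. So \eqref{bauer} shows that $\mathcal E$ lies within $o(1)$ of
$\Sigma$, and $g=o(1)$ on $\mathcal E$. All energies below are within
$e^{-2c_1q}$ of $\mathcal E$, and all phases are within $o(1)$ of $\R$. By
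\eqref{upper} and telescoping, for $0\le m\le q$ and $\alpha'\in\{\alpha,p/q\}$,
\begin{equation}\label{tele}
A_m(z,E)=\tO(\lambda^m),\qquad
A_m(z,E)-A_m^{\alpha'}(z',E')
=\tO\big(\lambda^m(|z-z'|+|E-E'|+q|\alpha-\alpha'|)\big).
\end{equation}
The Cayley--Hamilton theorem now gives
\begin{equation}\label{gordon}
A_q(z)+A_q(z-\delta)^{-1}=\tau(z)\,\mathrm{Id}+\tO(|\delta|\lambda^q).
\end{equation}
The left side maps $v(0)$ to $v(q)+v(-q)$. Hence
\begin{equation}\label{coarse}
|\tau(z,E)|\le R\qquad\text{if $z$ is a resonant phase for }E\in\mathcal E .
\end{equation}

\subsection{The corrected trace}

\begin{lemma}\label{frame}
Let $E_0\in\mathcal E\cap\R$ and $x_0\in\R$. There are $x_1\in x_0+\frac1q\Z$ and a
holomorphic map $\Xi:\{|z-x_1|<4r\}\to SL(2,\C)$, real on $\R$ and with
$\Xi=\tO(r^{-1})$, which have the following properties. Put
\[
B(z,E)=\Xi(z+\delta)A_q(z,E)\Xi(z)^{-1},\qquad T(z,E)=\tr B(z,E).
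\]
Then, for $|z-x_1|\le2r$ and complex $E$ with $|E-E_0|\le e^{-2c_1q}$,
\begin{gather}
|\partial_z^j(T-\tau)|\le R\qquad(j=0,1,2),\label{Ttau}\\
\big\|B(z)+B(z-\delta)^{-1}-\diag\big(T(z),T(z-\delta)\big)\big\|\le\omega .
\label{fine}
\end{gather}
\end{lemma}

Note that $\Xi$ does not depend on $E$.

\begin{proof}
\emph{A hyperbolic block.} In this step and the next the energy is $E_0$. By
\eqref{chambers}, there is a real $x'$ with $|x'-x_0|\le r$ and
$|\tau(x')|\ge\lambda^qq^2r^2$. By \eqref{tele}, $\|A_q(x')\|\ge\lambda^qr^2$. Put
$\ell=\lfloor q/8\rfloor$, and split $A_q(x')$ into four blocks of length $2\ell$
and at most seven further factors. For some $j\in\{0,1,2,3\}$ we get
\[
\|A_{2\ell}(x'+2j\ell\alpha)\|\ge c\lambda^{2\ell}r^{1/2}.
\]
Let $x_1=x_0+(2j+1)\ell p/q$. By \eqref{tele}, a change of $O(r)$ in the phase
changes this block by $\tO(\lambda^{2\ell}r)$. So there are standard basis vectors
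$\mathbf e,\mathbf e'$ such that
\[
|\mathbf e^TA_{2\ell}(z-\ell\alpha)\mathbf e'|\ge\lambda^{2\ell}r
\qquad(|z-x_1|<4r).
\]

\emph{The frame.} Define a row $\xi$ and a column $u$ by
\[
\xi(z)=\lambda^{-\ell}\mathbf e^TA_\ell(z,E_0),\qquad
u(z)=\lambda^{-\ell}A_\ell(z-\ell\alpha,E_0)\mathbf e' .
\]
Both are $\tO(1)$, and $|\xi u|\ge r$. Set
\[
\Xi(z)v=\Big(\xi v,\ \frac{\det(u,v)}{\xi u}\Big)^T .
\]
Then $\det\Xi=1$ and $\Xi^{\pm1}=\tO(r^{-1})$. By Cauchy's estimate,
$\Xi(z)^{-1}\Xi(z+\delta)=\mathrm{Id}+\tO(|\delta|r^{-3})$ for $|z-x_1|\le3r$. With
\eqref{tele}, this gives $T-\tau=\tO(Xr^{-3})$ on that disc. Another use of
Cauchy's estimate proves \eqref{Ttau}.

\emph{Three small entries.} Let $s$ be the second column of $\Xi(z)^{-1}$. Then
$\xi s=0$, $\det(u,s)=\xi u$ and $|s|=|\xi|$. The $\mathbf e$-components of
$A_\ell(z,E_0)u$ and $A_\ell(z,E_0)s$ are $\lambda^\ell\xi u$ and $0$. Taking the
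determinant of these two vectors, we find $|A_\ell(z,E_0)s|=\lambda^{-\ell}$. By
\eqref{tele},
\[
A_q(z,E)s=\tO\big(\lambda^q(\lambda^{-2\ell}+|E-E_0|)\big)=\tO(\lambda^qe^{-2c_1q}).
\]
This controls the second column of $B$. For the second row, write
$A_q(z)=A_\ell(z+\delta-\ell\alpha)A_{q-\ell}(z)$. For every vector $v$,
\[
\det\big(u(z+\delta),A_\ell(z+\delta-\ell\alpha,E)v\big)
=\lambda^{-\ell}\det(\mathbf e',v)+\tO(\lambda^\ell|E-E_0||v|).
\]
Altogether $B_{12}$, $B_{21}$ and $B_{22}$ are $\tO(\lambda^qr^{-2}e^{-2c_1q})$ for
$|z-x_1|\le3r$. For a function $f$, write $[f]=f(z)-f(z-\delta)$. The matrix in
\eqref{fine} equals
\[
\begin{pmatrix}-[B_{22}]&[B_{12}]\\ [B_{21}]&[B_{22}]\end{pmatrix}.
\]
By Cauchy's estimate it is $\tO(Xr^{-3}e^{-2c_1q})$, and its norm is therefore at
most $\omega$.
\end{proof}

Let $v(m)$ come from a solution with phase $z$ and energy $E$, and let $m_0\in\Z$.
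Put $z_j=z+m_0\alpha+j\delta$, where $z_0$ is taken modulo $1$ near $x_1$. Put also
$V_j=\Xi(z_j)v(m_0+jq)$. Then $V_{j+1}=B(z_j)V_j$. As long as $|z_j-x_1|\le2r$,
\eqref{fine} reads
\begin{equation}\label{rec}
\big|V_{j+1}+V_{j-1}-\diag\big(T(z_j),T(z_{j-1})\big)V_j\big|\le\omega|V_j| .
\end{equation}
In particular
\begin{equation}\label{convex}
|V_{j+1}|+|V_{j-1}|\ge\big(\min\{|T(z_j)|,|T(z_{j-1})|\}-\omega\big)|V_j| .
\end{equation}

\subsection{The position of a resonant phase}

Primes on $T$ denote derivatives in $z$.

\begin{lemma}\label{locate}
In the setting of Lemma \ref{frame}, let $E\in\mathcal E$ satisfy
$|E-E_0|\le e^{-2c_1q}$. Suppose that $E$ has a resonant phase within $r/2$ of
$x_0+\frac1q\Z$, and put $y=g(E)/2\pi$. Then there is $z_*$ with $\Im z_*=y$ and
$|z_*-x_1|\le r$ such that:
\begin{enumerate}
\item $|T(z_*)|\le4\eta$;
\item if $E$ is real and $\mu:=|T'(z_*)|\ge100\Lambda(b+y)$, then
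$y\le C\omega/\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the bounded solution at the resonant phase, with $|v(0)|=1$. Choose
$0\le m_0<q$ so that $|z_0-x_1|\le r/2+|\delta|$. Then $|V_0|\ge e^{-Cq}$, and
$|V_j|\le e^{Cq}$ for $|j\delta|\le r$. Put $J=\lfloor b/|\delta|\rfloor$, and let
$j_*$ maximize $2^{-|j|/J}|V_j|$ over $|j\delta|\le r$. Then $|j_*|\le CqJ$, so
$(|j_*|+J)|\delta|=o(r)$ by \eqref{sizes}. Moreover
\begin{equation}\label{nearmax}
|V_j|\le2|V_{j_*}|\qquad(|j-j_*|\le J).
\end{equation}
By \eqref{convex}, one of the points $z_{j_*},z_{j_*-1}$ satisfies
$|T|\le4+\omega$. We call it $z_*$. This proves (1).

For (2), note that $|T''|\le3\Lambda$ by \eqref{chambers} and \eqref{Ttau}. On the
rectangle $|\Re(z-z_*)|\le2b$, $0\le\Im z\le y$, we get
$|T'(z)-T'(z_*)|\le0.06\mu$. Since $T'$ is real on the lower side, $\Re T'$ has a
constant sign on the rectangle, and $|\Re T'|\ge0.8\mu$. This has two
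consequences.

First, for $J/2\le|j-j_*|\le J$, both $|T(z_j)|$ and $|T(z_{j-1})|$ are at least
$0.8\mu b/3-4\eta\ge20\eta$. For these $j$, \eqref{convex} gives
$|V_j|\le\frac12\max\{|V_{j-1}|,|V_{j+1}|\}$. Put $J'=\lfloor3J/4\rfloor$. Iterating
and using \eqref{nearmax}, we obtain $|V_j|\le C2^{-J/4}|V_{j_*}|$ when $|j-j_*|$
equals $J'$ or $J'+1$.

Second, for $|j-j_*|\le J$ the numbers $\Im T(z_j)$ have the same sign and modulus
at least $0.8\mu y$. Pair \eqref{rec} with $V_j$, take imaginary parts, and sum
over $|j-j_*|\le J'$. The terms containing $V_{j\pm1}$ telescope. Hence
\[
0.8\mu y\sum|V_j|^2\le\omega\sum|V_j|^2+C2^{-J/2}|V_{j_*}|^2 .
\]
Since $J\ge\lfloor e^{c_1q}\rfloor$ and $\omega\ge e^{-c_1q}$, this proves (2).
\end{proof}

\subsection{The band edges}\label{sec:edges}

\begin{definition}
An \emph{edge region} of sign $\sigma\in\{1,-1\}$ is a component $U$ of
\[
\{E\in\C:\ |\sigma\Delta(E)-2\lambda^q|<R'\}.
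\]
The number of zeros of $\sigma\Delta-2\lambda^q$ in $U$, counted with multiplicity,
is denoted by $d_U$.
\end{definition}

The edge regions are disjoint and lie in $\mathcal E$. We have $d_U\ge1$ and
$\sum_Ud_U=2q$. Put $x_0=0$ if $\sigma=1$, and $x_0=1/(2q)$ if $\sigma=-1$. Then
\begin{equation}\label{edge}
\sigma\tau(z,E)=\sigma\Delta(E)-2\lambda^q+2\lambda^q\big(1-\cos2\pi q(z-x_0)\big).
\end{equation}
So the zeros counted by $d_U$ are eigenvalues of $\mathsf H(x_0)$, and they are
real. For $E\in U$, the function $\tau(\cdot,E)$ has a zero within
$Cq^{-1}\sqrt{R'\lambda^{-q}}$ of $x_0$. By \eqref{bauer}, the connected set $U$ is
covered by $q$ discs of comparable radius. Thus \eqref{sizes} gives
$\operatorname{diam}U\le\frac12e^{-2c_1q}$.

For each $U$ we choose $E_0\in U\cap\R$, and fix the objects $x_1,\Xi,B,T$ given by
Lemma \ref{frame}. By \eqref{coarse} and \eqref{edge}, Lemma \ref{locate} applies
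to every $E\in U$.

Let $E\in\overline U$. By \eqref{Ttau} and Rouch\'e's theorem, $T(\cdot,E)$ has
exactly one critical point $z_c(E)$ with
\begin{equation}\label{zc}
|z_c(E)-x_1|<R/\Lambda .
\end{equation}
Put $\zeta(E)=\sigma T(z_c(E),E)$. Both $z_c$ and $\zeta$ are holomorphic in $E$ and
real for real $E$. Moreover
\begin{equation}\label{zeta}
|\zeta(E)-(\sigma\Delta(E)-2\lambda^q)|\le2R .
\end{equation}
Hence $\zeta$ takes each value of modulus at most $R'/2$ exactly $d_U$ times in
$U$, and takes no such value on $\partial U$. By \eqref{Ttau} and \eqref{zc},
$\sigma T''=2\Lambda\cos2\pi q(z-z_c)+O(qR)$. Integrating, we get for $|z-x_1|\le2r$
\begin{align}
\sigma T(z)&=\zeta+2\lambda^q\big(1-\cos2\pi q(z-z_c)\big)+O(qR|z-z_c|^2),
\label{well}\\
\sigma T(z)&=\zeta+(1+o(1))\Lambda(z-z_c)^2,\qquad
\sigma T'(z)=(2+o(1))\Lambda(z-z_c).\label{quad}
\end{align}

\section{The proof of (1) of Lemma \ref{key}}\label{sec:upper}

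For each gap $G$ with $h(G)\ge t_{n+1}$, choose $E_G\in G$ with
$g(E_G)=\min\{h(G),t_n\}$. Then $E_G\in\mathcal E$, and
\[
\int_{t_{n+1}}^{t_n}M(t)\,dt\le\sum_Gg(E_G).
\]
Put $K=10^6$, and divide the real line into three sets:
\begin{align*}
\mathcal R_1&=\{|\Delta|\ge2\lambda^q+R'\}\cup
\bigcup_U\{E\in U\cap\R:\zeta(E)>K\eta\},\\
\mathcal R_2&=\bigcup_U\{E\in U\cap\R:|\zeta(E)|\le K\eta\},\qquad
\mathcal R_3=\R\setminus(\mathcal R_1\cup\mathcal R_2).
\end{align*}
Let $I$, $II$ and $III$ be the sums of $g(E_G)$ over the $E_G$ in these sets. Each
subset of $\R$ used below is a union of $O(q)$ intervals. Indeed, its boundary
points solve one of boundedly many equations $\Delta=\mathrm{const}$ or
$\zeta=\pm K\eta$. We will also use
\begin{equation}\label{qX}
q_{n+1}X\lambda^{-q}\le1+2qa_{n+1}\lambda^{-q}.
\end{equation}

\subsection{The bound for $I$}

If $E\in\Sigma$, its resonant phases are real, so $|\Delta(E)|\le2\lambda^q+R$ by
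\eqref{coarse}. If in addition $E\in U$, then $z_*$ in Lemma \ref{locate} is real,
and \eqref{quad} gives $\zeta(E)\le4\eta$. Thus $\mathcal R_1$ is disjoint from
$\Sigma$ and meets only $O(q)$ gaps. Therefore $I\le Cqt_n$.

\subsection{The bound for $II$}

Let $E\in U$ be a complex energy with $|\zeta(E)|\le2K\eta$. By (1) of Lemma
\ref{locate} and \eqref{quad}, $|z_*-z_c|\le Cb$. By \eqref{zc} and \eqref{sizes},
$|\Im z_c|\le b$. So $g(E)\le Cb$. Lemma \ref{mass}, applied to $F=\zeta/(K\eta)$
on each $U$, gives
\[
N(\mathcal R_2)\le Cb\sum_Ud_U\le Cqb .
\]
By \eqref{count} with $n+1$ in place of $n$, at most $Cq(1+q_{n+1}b)$ of the points
$E_G$ lie in $\mathcal R_2$. Using \eqref{qX}, we obtain
\[
II\le Cqb+Cq\,q_{n+1}\frac{1+\omega}{\Lambda}\le Ca_{n+1}\lambda^{-q}+e^{-cq}.
\]

\subsection{The bound for $III$}

For $E\in\mathcal R_3$ put
\[
s(E)=\lambda^{-q/2}\max\{R',\,2\lambda^q-|\Delta(E)|\}^{1/2}.
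\]
We first show that
\begin{equation}\label{bulk}
g(E)\le X\lambda^{-q}e^{-c_1q/3}/s(E).
\end{equation}
There are two cases. In both we write $y=g(E)/2\pi$ and $s=s(E)$.

Suppose that $E\in U$ and $\zeta<-K\eta$. By (1) of Lemma \ref{locate} and
\eqref{quad},
\[
\big|\Lambda(z_*-z_c)^2-|\zeta|\big|\le5|\zeta|/K .
\]
Since $z_c$ is real, both $y$ and $b$ are at most $|z_*-z_c|/500$. Also
$\mu=(2+o(1))\Lambda|z_*-z_c|\ge\sqrt{\eta\Lambda}$. So (2) of Lemma \ref{locate}
applies, and $y\le C\sqrt{\omega/\Lambda}$. As $s^2=X\lambda^{-q}r^{-7}$ in this
case, \eqref{bulk} follows.

Suppose instead that $|\Delta(E)|\le2\lambda^q-R'$. Apply Lemmas \ref{frame} and
\ref{locate} with $E_0=E$, and with $x_0$ the real part of a resonant phase. This
is allowed, because \eqref{coarse} gives $y\le C\sqrt{R\lambda^{-q}}=o(r)$. We get
$|\tau(z_*)|\le2R$, and so
\[
\cos2\pi qz_*=\pm(1-s^2/2)+o(s^2).
\]
Hence $y=o(s/q)$ and $|\sin2\pi qz_*|\ge s/2$. By \eqref{Ttau}, $\mu\ge q\lambda^qs$.
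Since $b=o(s/q)$ as well, (2) of Lemma \ref{locate} gives
$y\le C\omega/(q\lambda^qs)$. This proves \eqref{bulk}.

Next let $R'\lambda^{-q}\le s^2\le1$, and put
$F=(\Delta\mp2\lambda^q)/(s^2\lambda^q)$. If $|F(E)|\le2$, then $E\in\mathcal E$. By
\eqref{coarse}, a resonant phase satisfies $|\cos2\pi qz\mp1|\le2s^2$, so
$g(E)\le Cs/q$. Lemma \ref{mass} with $d=q$ now gives
\[
N(\{E\in\mathcal R_3:s(E)\le s\})\le Cs .
\]
For $s>1$ this inequality is trivial. By \eqref{count}, at most $C(q+q_{n+1}s)$ of
the points $E_G\in\mathcal R_3$ have $s(E_G)\le s$. We sum \eqref{bulk} over the
$O(q)$ dyadic ranges of $s$ between $\sqrt{R'\lambda^{-q}}$ and $2$. With
\eqref{qX}, this yields
\[
III\le Cq^2\sqrt{X\lambda^{-q}}+Cq\,q_{n+1}X\lambda^{-q}e^{-c_1q/3}
\le a_{n+1}\lambda^{-q}+e^{-cq}.
\]
The bounds for $I$, $II$ and $III$ prove (1) of Lemma \ref{key}.\qed

\section{The proof of (2) and (3) of Lemma \ref{key}}\label{sec:lower}

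In this section $n$ is critical. Put $w=\Lambda^{-1/2}$. Then
\begin{equation}\label{crit}
X\le r^{-1},\qquad R\le r^{-7},\qquad \omega=o(1),\qquad
\frac w{|\delta|}\asymp a_{n+1}\lambda^{-q/2}\ge\lambda^{q/3}.
\end{equation}
We define
\[
S_n=\bigcup_U\{E\in U\cap\R:\ |\zeta(E)|\le1\}.
\]

\subsection{The proof of (2)}

The main step is a lower bound for $g$ very close to the real axis.

\begin{lemma}\label{tunnel}
There are $c_2,c_3>0$ such that, for $t=\exp(-c_2w/|\delta|)$ and every $E\in S_n$,
\[
g(E+it)\ge c_3w .
\]
\end{lemma}

Assume this for the moment. The Thouless formula shows that $L(E+it)-L(E)$ is
nonnegative and has integral $\pi t$ over $\R$ \cite{Surace}. Since $g=0$ on
$\Sigma$, it follows that $|\Sigma\cap S_n|\le\pi t/(c_3w)$. By \eqref{crit}, this
is (2) of Lemma \ref{key}.

\begin{proof}[Proof of Lemma \ref{tunnel}]
Let $E\in S_n\cap U$. Write $z_c=z_c(E)\in\R$ and $\zeta=\zeta(E)\in[-1,1]$. Let
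$\psi\neq0$ solve $H_{z_c}\psi=(E+it)\psi$ and be square summable at $+\infty$.
Green's identity gives $t\sum_{l\ge m}|\psi_l|^2\le|\psi_m\psi_{m-1}|$. Hence
\begin{equation}\label{mono}
|v(m')|\le t^{-1/2}|v(m)|\qquad(m'\ge m).
\end{equation}
By \eqref{crit}, $t$ is smaller than any exponential in $q$. So we may use
\eqref{gordon} and \eqref{convex} for this solution with $\tau$ and $T$ evaluated
at $E$, provided that we replace $\omega$ by $2\omega$.

\emph{Passages through the well.} For each integer $l\ge1$, choose $m_l$ with
\[
l/|\delta|\le m_l<l/|\delta|+q,\qquad
m_lp\equiv-l\operatorname{sgn}\delta\pmod q .
\]
Then $\dist(m_l\alpha,\Z)\le|\delta|$. Fix $l$, and consider the sites $m_l+jq$ for
$|j|\le J_1:=\lfloor1/(2q|\delta|)\rfloor-1$. Their phases are within $|\delta|$ of
$z_c+j\delta$ modulo $1$. Put
\[
\Phi(u)=\zeta+2\lambda^q(1-\cos2\pi qu).
\]
Fix a small absolute constant $\theta_0>0$. Let $J_2=\lfloor r/|\delta|\rfloor$, and
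let $J_3\ge2$ be the least integer with $\Phi((J_3-2)|\delta|)\ge2+\theta_0$. For
$J_3\le|j|\le J_1$ define $k_j>0$ by
\[
2\cosh k_j=(1-\lambda^{-3q/4})\,\Phi\big((|j|-2)|\delta|\big)-2\omega .
\]
These numbers increase with $|j|$, and $c(\theta_0)\le k_j\le Cq$.

We claim that $f_{j+1}+f_{j-1}\ge2\cosh(k_j)f_j$ in the following two situations.
The first is $J_3\le|j|\le J_2$, with $f_j=|V_j|$ and $m_0=m_l$. Here the claim
follows from \eqref{convex} and \eqref{well}, because the error in \eqref{well} has
relative size $O(qR/\Lambda)$. The second is $J_2\le|j|\le J_1$, with
$f_j=|v(m_l+jq)|$. Here it follows from \eqref{gordon}. Indeed
$\sigma\tau(z_c+u)=\Phi(u)+O(R)$ by \eqref{edge}--\eqref{zeta}, and
$\Phi\ge\lambda^qr^2$ in this range.

Apply Lemma \ref{barrier} to each of the four intervals of $j$ just described. Its
last hypothesis is supplied by \eqref{mono}. Use \eqref{mono} once more between
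$j=-J_3$ and $j=J_3$. This gives
\begin{equation}\label{passage}
\ln\frac{|v(m_l-J_1q)|}{|v(m_l+J_1q)|}\ge\sum_{J_3\le|j|\le J_1}k_j-C\ln\frac1t-Cq .
\end{equation}

\emph{The sum of the $k_j$.} Set $\arccosh_+a=\arccosh\max\{1,a\}$. For $a\ge-2$,
Jensen's formula says that
$\arccosh_+(a/2)=\int_\T\ln|a-2\cos2\pi\phi|\,d\phi$. Use this formula,
interchange the integrals, and use it again. We obtain
\begin{align*}
\int_{|u|\le1/(2q)}\arccosh_+\frac{\Phi(u)}2\,du
&=\gamma+\frac1q\int_\T\arccosh_+\Big(1+\frac{\zeta-2\cos2\pi\phi}{2\lambda^q}\Big)d\phi\\
&\ge\gamma+4c_3w,
\end{align*}
where $c_3>0$ is absolute. For the inequality, note that
$\zeta-2\cos2\pi\phi\ge\frac12$ when $\cos2\pi\phi\le-\frac34$.

The set where $\Phi<2+\theta_0$ contributes at most $C\sqrt{\theta_0}\,w$ to the
integral on the left. We choose $\theta_0$ so that this is at most $c_3w$. Where
$\Phi\ge2+\theta_0$, replacing $\Phi$ by $(1-\lambda^{-3q/4})\Phi-2\omega$ lowers
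the integrand by at most $C(\lambda^{-3q/4}+\omega/\Phi)$. The integral of this
loss is at most $C(\lambda^{-3q/4}+\omega w)=o(w)$. Comparing a monotone sum with
an integral, we find
\[
\sum_{J_3\le|j|\le J_1}k_j\ge\frac{\gamma+2c_3w}{|\delta|}-Cq .
\]

\emph{Conclusion.} The sites $m_l+J_1q$ and $m_{l+1}-J_1q$ are $O(q)$ apart, so
$\ln|v|$ changes by $O(q)$ between them. Add the inequalities \eqref{passage} over
$l$. If $c_2$ is small enough, then by \eqref{crit}
\[
\liminf_{m\to\infty}\frac1m\ln|v(m)|\le-(\gamma+c_3w).
\]
On the other hand, $|v(m)|\ge|v(0)|/\|A_m(z_c,E+it)\|$. So the left side is at
least $-L(E+it)$, and the lemma follows.
\end{proof}

\subsection{The proof of (3)}

We first show that every edge region satisfies
\begin{equation}\label{massU}
N(S_n\cap U)\ge c\,d_Uw .
\end{equation}

Let $x$ be real with $|x-x_1|\le w/10$. By \eqref{Ttau}, \eqref{edge} and
Rouch\'e's theorem, the function $E\mapsto T(x,E)$ takes each value in $[-2,2]$
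exactly $d_U$ times in $U$. By (1) of Lemma \ref{rotation}, it takes these values
only at real points. It therefore has no critical value in $(-2,2)$. So $U\cap\R$
contains $d_U$ disjoint intervals, each mapped by $T(x,\cdot)$ monotonically onto
$[-\frac12,\frac12]$. By \eqref{quad} and \eqref{zc}, these intervals lie in $S_n$.

Fix one of them, and write $T(x,E)=2\cos\varphi$ on it. The angle $\varphi$ ranges
over an interval of length greater than $\frac12$. Put $D=200$ and
\[
\Pi_j=\Xi(x+j\delta)A_{jq}(x,E)\Xi(x)^{-1}\qquad(0\le j\le D),
\]
so that $\Pi_0=\mathrm{Id}$ and $\Pi_1=B(x)$. By \eqref{quad} and \eqref{crit},
$T(x+j\delta)-T(x)=O(|\delta|/w)=o(1)$. Thus \eqref{fine} gives
\[
\Pi_{j+1}+\Pi_{j-1}=2\cos\varphi\cdot\Pi_j+o(\|\Pi_j\|).
\]
Since $D$ is fixed, it follows that
\[
\Pi_D=\frac{\sin D\varphi}{\sin\varphi}B(x)
-\frac{\sin(D-1)\varphi}{\sin\varphi}\,\mathrm{Id}+o(\|B(x)\|).
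\]
Write $\sk Q=Q_{21}-Q_{12}$. Every $Q\in SL(2,\R)$ satisfies
$(\tr Q)^2+(\sk Q)^2=\|Q\|_{HS}^2+2$. Hence $|\sk B(x)|\ge\|B(x)\|$ on our interval,
and $\sk B(x)$ has a constant sign there. At the points where $\sin D\varphi=\pm1$,
the signs of $\sk\Pi_D$ therefore alternate. So $\sk\Pi_D$ has at least $D/7-2$
sign changes on the interval.

By (2) of Lemma \ref{rotation}, the restriction of $H_x$ to $[0,Dq-1]$ has at least
$20d_U$ eigenvalues in $S_n\cap U$. This holds for every real $x$ with
$|x-x_1|\le w/10$.

The orbit of any phase visits this arc with frequency $w/5$. Two visits are at
least $q$ apart, because $w/5<1/(2q)$. So we can select disjoint boxes of length
$Dq$, each starting at a visit, with frequency at least $w/(5D)$. Decoupling one
box is a perturbation of rank at most $4$. The set $S_n\cap U$ has at most $2d_U$
components. Hence each selected box accounts for at least $20d_U-8d_U$ eigenvalues
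in $S_n\cap U$. Passing to the infinite volume limit proves \eqref{massU}.

Finally, $\mathsf H(x_0)$ differs from the restriction of $H_{x_0}$ to $[0,q-1]$ by
a matrix of rank two plus a matrix of norm $o(1)$. So the normalized counting
measure of its eigenvalues converges to $N$. The edge regions have diameter
$o(1)$, and $N$ has no atoms. For large $n$, the sum of $d_U$ over the regions
with $U\cap\R\subset I$ is therefore at least $qN(I)$. By \eqref{massU},
\[
N(I\cap S_n)\ge cN(I)\,qw=\frac c{2\pi}N(I)\lambda^{-q/2}.
\]
This completes the proof of Lemma \ref{key}.\qed

\section{Appendix}

\subsection{A cone estimate}

\begin{lemma}\label{cone}
Let $(B_j)_{j\in\Z}$ be the matrices along an orbit of a uniformly hyperbolic
$SL(2,\C)$ cocycle. Let $P$ be the projection onto the stable direction along the
unstable one at time $0$. Suppose that $0<\theta<1$, $\sigma\theta^2\ge1000$, and
\[
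\|B_j\|\ge\sigma,\qquad \|B_{j+1}B_j\|\ge2\theta\|B_{j+1}\|\,\|B_j\|\qquad(j\in\Z).
\]
Then $\|B_0P\|\le8/(\sigma\theta^2)$.
\end{lemma}

\begin{proof}
Write $B_j=\|B_j\|\mathbf a_j\mathbf b_j^*+Q_j$, with unit vectors
$\mathbf a_j,\mathbf b_j$, $Q_j\mathbf b_j=0$ and $\|Q_j\|=\|B_j\|^{-1}$. The
hypotheses give $|\mathbf b_{j+1}^*\mathbf a_j|\ge2\theta-3\sigma^{-2}\ge\theta$. We
use the inequality $\big||\mathbf b^*v|-|\mathbf b^*v'|\big|\le|\det(v,v')|$, valid
for unit vectors.

Let $\mathcal C_j=\{v:|\mathbf b_j^*v|\ge\theta|v|/2\}$. If $v\in\mathcal C_j$, then
$|B_jv|\ge2|v|$. Also, the sine of the angle between $B_jv$ and $\mathbf a_j$ is at
most $2/(\sigma^2\theta)\le\theta/4$. Hence
$|\mathbf b_{j+1}^*B_jv|\ge\frac34\theta|B_jv|$, and $B_jv\in\mathcal C_{j+1}$.

So the unit stable vector $s_j$ at time $j$ is not in $\mathcal C_j$. By
compactness, some unit vector $u$ has its whole backward orbit in the cones. This
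vector is unstable, and $|\mathbf b_0^*u|\ge\frac34\theta$. Therefore
$|\det(u,s_0)|\ge\theta/4$ and $|\det(\mathbf a_0,s_1)|\ge\theta/2$. Now
\[
1\ge|\det(\mathbf b_0,s_0)|=\|B_0\|\,|B_0s_0|\,|\det(\mathbf a_0,s_1)|
\]
gives $|B_0s_0|\le2/(\sigma\theta)$. Since $\|B_0P\|=|B_0s_0|/|\det(u,s_0)|$, the
lemma follows.
\end{proof}

\subsection{Decay across a barrier}

\begin{lemma}\label{barrier}
Let $k_0,\dots,k_J$ be a monotone sequence in $[k_*,k^*]$, where $k_*>0$. Let
$f_0,\dots,f_J$ be positive, with
\[
f_{j+1}+f_{j-1}\ge2\cosh(k_j)f_j\quad(0<j<J),\qquad f_J\le Yf_j\quad(0\le j\le J).
\]
Then
\[
\ln(f_0/f_J)\ge\sum_{j=0}^Jk_j-2\ln Y-C(k_*)\,k^* .
\]
\end{lemma}

\begin{proof}
The sequence $f$ is convex. Let $m$ be a point where it is minimal. Then
$\varrho_j=\ln(f_{j-1}/f_j)\ge0$ for $0<j\le m$. For $0<j<m$, the hypothesis says
that
\[
\varrho_j\ge F_j(\varrho_{j+1}),\qquad F_j(\varrho)=\ln(2\cosh k_j-e^{-\varrho}).
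\]
The map $F_j$ fixes $k_j$. On $[0,\infty)$ it satisfies
$0<F_j'\le\vartheta:=(2\cosh k_*-1)^{-1}<1$. So the numbers
$d_j=\max\{k_j-\varrho_j,0\}$ satisfy
\[
d_j\le\vartheta\,(d_{j+1}+|k_j-k_{j+1}|),\qquad d_m\le k^* .
\]
Their sum is thus at most $C(k_*)k^*$, and
$\ln(f_0/f_m)\ge\sum_{j\le m}k_j-C(k_*)k^*$. In the same way,
$\ln(f_J/f_m)\ge\sum_{j\ge m}k_j-C(k_*)k^*$. Add these two inequalities and
subtract $2\ln(f_J/f_m)\le2\ln Y$.
\end{proof}

\subsection{Counting eigenvalues}

\begin{lemma}\label{rotation}
Let $x\in\R$, $m\ge2$ and $Q_1,Q_2\in SL(2,\R)$. Put $\Pi(E)=Q_1A_m(x,E)Q_2$.
\begin{enumerate}
\item If $E\notin\R$, then $\tr\Pi(E)\notin[-2,2]$.
\item If $\sk\Pi=\Pi_{21}-\Pi_{12}$ has at least $\nu$ sign changes on an interval
$I$, then the restriction of $H_x$ to $[0,m-1]$ has at least $\nu-3$ eigenvalues
in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $\Im E>0$. As a M\"obius map, $A_m(x,E)$ sends the closed upper
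half-plane into a compact subset of the open one, and so does $\Pi(E)$. Thus
$\Pi(E)$ has an attracting fixed point, and its eigenvalues are not on the unit
circle.

(2) Identify $\R^2$ with $\C$. Then $\Pi v=av+a'\bar v$, where
$2a=\tr\Pi+i\sk\Pi$ and $|a|>|a'|$. Let $\Theta(E)$ be a continuous argument of $a$.
For $|v|=1$,
\[
\arg(\Pi v/v)=\Theta+\arg\Big(1+\frac{a'\bar v}{av}\Big).
\]
The last term has modulus less than $\pi/2$, and its mean over $v$ is zero. By the
monotonicity of the Pr\"ufer angle, all vectors $\Pi(E)v$ turn in the same
direction as $E$ increases. So $\Theta$ is monotone. The $\nu$ sign changes of
$\sin\Theta$ force $\Theta$ to vary by at least $(\nu-1)\pi$ on $I$. Hence every
$\Pi(E)v$ turns by at least $(\nu-2)\pi$. With $v$ parallel to $Q_2^{-1}(1,0)^T$,
this shows that the upper left entry of $A_m(x,E)$ has at least $\nu-3$ zeros in
$I$. That entry is the characteristic polynomial of the restriction.
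\end{proof}

\end{document}
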